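\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\Sp{\mathbb S}
\newcommand\av[1]{\langle #1\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Doublings of the Clifford torus]{Morse index and uniqueness of lattice doublings of the Clifford torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the minimal doublings of the Clifford torus in $\Sp^3$ whose necks form a lattice, such as those of Kapouleas and Yang. As the genus $g$ tends to infinity, the ratio between Morse index and genus converges to a number which we express through the Weierstrass functions of the limit lattice. For the Kapouleas--Yang surfaces it lies strictly between $2$ and $3$. For asymptotically hexagonal lattices the index is exactly $3g$ and the nullity is $6$. We also prove that these doublings are determined by their lattice, so that the gluing and min-max constructions give the same surfaces.
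\end{abstract}
\maketitle

\section{Introduction and main results}

We consider closed embedded minimal surfaces $M$ in the round sphere $\Sp^3\subset\C^2$ and their second variation
\begin{equation}\label{1.1}
\int_M|\nabla f|^2-(|A|^2+2)f^2 .
\end{equation}
The index and the nullity of \eqref{1.1} are denoted by $\ind(M)$ and $\nul(M)$.

For surfaces of bounded area the index is comparable to the genus $g$, by the lower bound of Savo \cite{Sa} (see \cite{Ca} for an improvement) and the upper bound of Ejiri--Micallef \cite{EM}. Its value is known for very few surfaces with $g\ge2$. Kapouleas--Wiygul \cite{KW} proved that the Lawson surface $\xi_{g,1}$ has index $2g+3$, and Kapouleas--Zou \cite{KZ} that the equator-poles doubling of a great sphere has index $2g+5$ for large $g$. See Karpukhin--Schulz \cite{KS} for a recent list and for a different proof of the first result. In these examples all but boundedly many handles lie along a circle. The index of torus doublings is mentioned in \cite{KZ} as work in progress.

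The first gluing construction of a doubling is due to Kapouleas--Yang \cite{KY}. Their surface consists of two copies of the Clifford torus $\mathcal C=\{|z_1|=|z_2|\}$ joined by $m^2$ catenoidal necks on a square lattice, so its handles fill a two-dimensional region. Rectangular lattices were treated in \cite{W,KM}. Doublings were also obtained by min-max methods, by Ketover--Marques--Neves \cite{KMN} for square lattices and by Ketover \cite{Ke} in lens spaces. To our knowledge the growth rate of the index of the Kapouleas--Yang surfaces has not been determined. It is also expected, but not known, that doublings are uniquely determined by their description (see \cite[Remark 5.23]{KM} and \cite[Remark 1.1]{KZ}). We settle both questions for lattice doublings.

Let $\mathbf T=\Sp^1\times\Sp^1$ act diagonally on $\C^2$. A subgroup $\Gamma\subset\mathbf T$ of finite order $k$ determines the lattice of covolume one
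\[
\Lambda_\Gamma:=\big\{\lambda\in\R^2:\ (e^{2\pi i\lambda_1/\sqrt k},e^{2\pi i\lambda_2/\sqrt k})\in\Gamma\big\}.
\]
Let $\mathcal M(\Gamma)$ be the set of closed embedded $\Gamma$-invariant minimal surfaces in $\Sp^3$ of genus $k+1$ and area at most $5\pi^2$. We study sequences such that
\begin{equation}\label{H}
M_j\in\mathcal M(\Gamma_j),\qquad k_j=|\Gamma_j|\to\infty,\qquad \Lambda_{\Gamma_j}\to\Lambda_\infty ,
\end{equation}
and we write $g_j=k_j+1$. The surfaces of \cite{KY} and of \cite{KMN} satisfy \eqref{H}, with $\Gamma=\Z_m\times\Z_m$ and $\Lambda_\infty=\Z[i]$.

Let $\Lambda\subset\C=\R^2$ be a lattice of covolume one, with Weierstrass functions $\wp$ and $\zeta$. By Legendre's relation there is a unique $s_2\in\C$ such that $Z(w):=\zeta(w)-s_2w-\pi\bar w$ is $\Lambda$-periodic. We set
\begin{equation}\label{defB}
B(w):=Z(w)^2-\wp(w)+2s_2,\qquad
\kappa(\Lambda):=\operatorname{area}\big\{w\in\C/\Lambda:\ |B(w)|<2\pi\big\}.
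\end{equation}

\begin{Thm}\label{th1}
Assume \eqref{H}. Then $\ind(M_j)+\nul(M_j)\le 3g_j+6$ for large $j$, and
\[
\lim_{j\to\infty}\frac{\ind(M_j)}{g_j}=2+\kappa(\Lambda_\infty),\qquad
\lim_{j\to\infty}\frac{\nul(M_j)}{g_j}=0 .
\]
In particular the Kapouleas--Yang surface of genus $m^2+1$ has index $\big(2+\kappa(\Z[i])\big)m^2+o(m^2)$, where $0<\kappa(\Z[i])<1$.
\end{Thm}

A rough numerical integration, which we do not use, gives $2+\kappa(\Z[i])\approx2.79$. For the square lattice we determine only the leading term. For the hexagonal lattice we obtain the exact value.

\begin{Thm}\label{th2}
If \eqref{H} holds and $\Lambda_\infty$ is hexagonal, then
\[
\ind(M_j)=3g_j,\qquad \nul(M_j)=6\qquad\text{for large }j.
\]
Such sequences exist. Moreover every number in $[2,3]$ is the limit of the ratio between index and genus along a sequence of closed embedded minimal surfaces in $\Sp^3$.
\end{Thm}

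The same estimates yield uniqueness.

\begin{Thm}\label{th3}
If $M_j,\widehat M_j\in\mathcal M(\Gamma_j)$ satisfy \eqref{H}, then for large $j$ they differ by a rotation in $\mathbf T$. In particular, for large $m$ the doublings of genus $m^2+1$ constructed in \cite{KY} and in \cite{KMN} are congruent.
\end{Thm}

Each neck carries one negative direction and two horizontal translations. The eigenvalues produced by the translations are exponentially small in $k$, and the problem is to find their signs. The same picture occurs for solutions of semilinear equations with a fixed number of spikes, where the signs are given by the Hessian of a reduced energy \cite{BLR,ILY}. As in the local Pohozaev identities of Ianni--Luo--Yan \cite{ILY}, we pair with exact solutions of the linearized equation in order to move the computation away from the concentration points. Here the exact solutions come from Killing fields. Since the number of necks diverges, we first decompose along the characters of $\Gamma$, as is done for a cyclic group in \cite{KZ}. Each character then gives a Hermitian form on $\C^4$.

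The description of the sheets by a Green function, with the matching condition \eqref{match}, comes from Kapouleas' linearized doubling \cite{K,KM}. Chu--Stern \cite{ChS} related it to a Coulomb-type energy. Our limit form turns out to be the one that governs the oscillations of a lattice of point vortices. Its expression by Weierstrass functions, the stability of the hexagonal lattice and the instability of the square one go back to Tkachenko \cite{Tk}. We prove the facts about it that we need.

The paper is organized as follows.
\begin{itemize}
\item Section \ref{s2} contains the Bloch decomposition and facts on Green functions and on the catenoid.
\item In Section \ref{s3} we describe any sequence satisfying \eqref{H}. No estimate from the gluing constructions is used.
\item In Section \ref{s4} we reduce the second variation to a form on $\C^4$.
\item Theorems \ref{th1} and \ref{th2} are proved in Section \ref{s5}, and Theorem \ref{th3} in Section \ref{s6}.
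\item The Appendix deals with the function $B$.
\end{itemize}

We omit the index $j$. All our claims can be checked along subsequences, so we pass to subsequences freely. Constants $C$ do not depend on $j$ or on the character. We write $r=|x|$, $D_s=\{r<s\}$, and $\av{w}_s$ for the mean of $w$ on $\partial D_s$. For a Hermitian form, $n_-$ (resp.\ $n_\le$) is the largest dimension of a subspace on which it is negative definite (resp.\ nonpositive).

\section{Basic results}\label{s2}

\subsection{The quotient surface}

\begin{Lem}\label{lemC}
If \eqref{H} holds, then $M\to2\mathcal C$ as varifolds, and $M\to\mathcal C$ in the Hausdorff distance.
\end{Lem}
\begin{proof}
The groups $\Gamma$ become dense in $\mathbf T$, so a limit is a nonzero $\mathbf T$-invariant stationary integral varifold. Away from the two singular orbits, which carry no mass, its support is a locally finite union of orbits. Each of these must be minimal. Hence the limit is $n\mathcal C$, and $n\le2$ because $\mathcal C$ has area $2\pi^2$. If $n=1$, Allard's theorem shows that $M$ is a torus, which is false. Hausdorff convergence follows from the monotonicity formula.
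\end{proof}

Put $\Lambda=\Lambda_\Gamma$, $\T=\R^2/\Lambda$, $\ell=\pi\sqrt{2/k}$ and $\mu=4\ell^2$. Fix $r_0>0$ such that $D_{3r_0}$ embeds in $\T$ for all $j$. We use the coordinates
\[
(x,z)\longmapsto\big(\cos(\ell z+\tfrac\pi4)e^{i\sqrt2\ell x_1},\ \sin(\ell z+\tfrac\pi4)e^{i\sqrt2\ell x_2}\big)
\]
and divide the round metric by $\ell^2$. It becomes
\begin{equation}\label{metric}
(1-\sin2\ell z)\,dx_1^2+(1+\sin2\ell z)\,dx_2^2+dz^2 .
\end{equation}
The surface $M$ is connected by Frankel's theorem. By Lemma \ref{lemC} it misses the singular orbits, so $\Gamma$ acts freely on it and preserves its sides. Thus $S:=M/\Gamma\subset\T\times\R$ is an orientable minimal surface of genus two. By Lemma \ref{lemC} and Gauss--Bonnet,
\begin{equation}\label{GB}
\ell\max_S|z|\to0,\qquad \operatorname{area}(S)\to2,\qquad\int_S|A|^2\to8\pi .
\end{equation}
Since $\operatorname{Hess}z=\ell\cos(2\ell z)(dx_2^2-dx_1^2)$, we have on $S$
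\begin{equation}\label{eqz}
\Delta_Sz+h(z)=O(\ell|\nabla_S z|^2),\qquad h(z):=2\ell\tan2\ell z=\mu z+O(\ell^4|z|^3).
\end{equation}
For a graph $z=u(x)$ of small slope the minimal surface equation reads
\begin{equation}\label{equ}
\mathsf a^{il}(\ell u,\nabla u)\,\partial_{il}u+h(u)=\ell\,\mathsf b(\ell u,\nabla u),
\end{equation}
with fixed smooth functions $\mathsf a^{il}=\delta^{il}+O(|\ell u|+|\nabla u|^2)$ and $\mathsf b=O(|\nabla u|^2)$.

Let $\Lambda^*=\{\gamma:\gamma\cdot\Lambda\subset2\pi\Z\}$. The characters of $\Gamma$ are $\lambda\mapsto e^{i\theta\cdot\lambda}$ with $\theta\in\frac{2\pi}{\sqrt k}\Z^2/\Lambda^*$. We choose a set $\Theta$ of $k$ representatives of minimal length, so that $|\theta+\gamma|\ge|\gamma|/2$ for $\theta\in\Theta$, $\gamma\in\Lambda^*$. Let $H_\theta(S)$ and $H_\theta(\T)$ be the spaces of complex $H^1_{loc}$ functions, on the lift of $S$ and on $\R^2$ respectively, which are multiplied by $e^{i\theta\cdot\lambda}$ under translation by $\lambda\in\Lambda$. We write $\|\cdot\|$ for the $H^1$ norm of $H_\theta(\T)$. If $\ind_\theta$ and $\nul_\theta$ are the index and nullity of
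\[
Q(f):=\int_S|\nabla f|^2-(|A|^2+2\ell^2)|f|^2
\]
on $H_\theta(S)$, then
\begin{equation}\label{bloch}
\ind(M)=\sum_{\theta\in\Theta}\ind_\theta,\qquad\nul(M)=\sum_{\theta\in\Theta}\nul_\theta .
\end{equation}
Let $n_\theta$ (resp.\ $n^0_\theta$) be the number of $\xi\in\theta+\Lambda^*$ with $|\xi|^2<\mu$ (resp.\ $|\xi|^2\le\mu$). For $\xi=2\pi n/\sqrt k$ with $n\in\Z^2$ we have $|\xi|^2=\mu|n|^2/2$. Hence
\begin{equation}\label{59}
\sum_\theta n_\theta=5,\qquad\sum_\theta n_\theta^0=9,\qquad|\theta|^2\ge\mu/2\quad\text{if }\theta\ne0 .
\end{equation}

\subsection{Green functions}
Define
\[
G_\theta(x):=2\pi\sum_{\gamma\in\Lambda^*\setminus\{0\}}\frac{e^{i(\theta+\gamma)\cdot x}}{\mu-|\theta+\gamma|^2},\qquad
\Phi:=\frac{2\pi}\mu+G_0,\qquad\Psi_\theta:=G_\theta-G_0 .
\]
On a fundamental cell, $(\Delta+\mu)G_\theta=2\pi(\delta_0-e^{i\theta\cdot x})$ and $(\Delta+\mu)\Phi=2\pi\delta_0$. The function $G_0$ is even, and $G_0-\log r$ is bounded in $C^1(D_{2r_0})$.

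In $D_{3r_0}$ we have $(\Delta+\mu)\Psi_\theta=2\pi(1-e^{i\theta\cdot x})$. By interior regularity $\Psi_\theta$ is smooth there, and it depends smoothly on $(\theta,\mu,\Lambda)$, regarded as independent parameters, up to $\mu=0$. From $G_\theta(-x)=\overline{G_\theta(x)}=G_{-\theta}(x)$ we see that $\Psi_\theta(0)$ and $\nabla^2\Psi_\theta(0)$ are real and even in $\theta$, while $\nabla\Psi_\theta(0)$ is purely imaginary. As $\Psi_0=0$,
\begin{equation}\label{small}
\Psi_\theta(0)=O(|\theta|^2),\qquad\nabla\Psi_\theta(0)=O(|\theta|),\qquad\nabla^2\Psi_\theta(0)=O(|\theta|^2).
\end{equation}

\begin{Lem}\label{lemH}
For $\mu=0$ and $\theta\neq0$ in the Voronoi cell of $\Lambda^*$, the real symmetric matrix
\[
\mathbf H(\theta):=\nabla^2\Psi_\theta(0)+2\pi\frac{\theta\otimes\theta}{|\theta|^2}
\]
has eigenvalues $\pi\pm\frac12|B(w)|$, where $w=i\theta/2\pi$.
\end{Lem}
\begin{proof}
The map $\theta\mapsto w$ sends $\Lambda^*$ onto $\Lambda$. Let $U=G_\theta-2\pi|\theta|^{-2}e^{i\theta\cdot x}$, so that $\mathbf H=\nabla^2(U-G_0)(0)$. Regard $x$ as a complex variable. Then $2\partial U$ is meromorphic, with multipliers $e^{i\theta\cdot\lambda}$ and simple poles on $\Lambda$, of residue $1$ at the origin. By Liouville's theorem these properties determine it. If $\sigma_\Lambda$ is the Weierstrass sigma function, we get
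\[
2\partial U=\frac{\sigma_\Lambda(x+w)}{\sigma_\Lambda(x)\sigma_\Lambda(w)}e^{-(s_2w+\pi\bar w)x}
=\frac1x+Z(w)+\frac{Z(w)^2-\wp(w)}2\,x+O(|x|^2),
\]
because the middle expression has multipliers $e^{\pi(\bar\lambda w-\lambda\bar w)}=e^{i\theta\cdot\lambda}$. Similarly $2\partial G_0=Z(x)=x^{-1}-s_2x-\pi\bar x+O(|x|^3)$. Therefore $\operatorname{tr}\mathbf H=2\pi$ and $\mathbf H_{11}-\mathbf H_{22}-2i\mathbf H_{12}=B(w)$.
\end{proof}

\subsection{The limit problem on the catenoid}
Parametrize $\mathcal K=\{r=\cosh z\}$ by $(\cosh t\cos\varphi,\cosh t\sin\varphi,t)$. Its Jacobi equation is $f_{tt}+f_{\varphi\varphi}+2\sech^2t\,f=0$. By separation of variables, the solutions which are $O(1+|t|)$ are spanned by
\begin{equation}\label{jac}
t\tanh t-1,\qquad\tanh t,\qquad\sech t\cos\varphi,\qquad\sech t\sin\varphi .
\end{equation}
The first one has two zeros in $(-2,2)$, so $\{|t|<2\}$ is unstable. We write $f=\sum_nf_n(t)e^{in\varphi}$.

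\begin{Lem}\label{lemK}
For every large $b$, the form
\[
\int_{|t|\le b}\big(|\nabla f|^2-2\sech^2t\,|f|^2\big)\,dt\,d\varphi-\frac{2\pi}{b-2/3}\big(|f_0(b)|^2+|f_0(-b)|^2\big)
\]
is coercive on the subspace of $H^1$ defined by
\begin{equation}\label{constr}
f_1(0)=f_{-1}(0)=f_0(1)=f_0(-1)=0 .
\end{equation}
\end{Lem}
\begin{proof}
The form is a compact perturbation of the squared $H^1$ norm, so it suffices to prove that it is positive on each mode. This is clear for $|n|\ge2$. Suppose that $Y''+2\sech^2t\,Y=0$, that $Y>0$ on $(t_0,b]$, and that $Y(t_0)=\phi(t_0)=0$. Then
\begin{equation}\label{gs}
\int_{t_0}^b|\phi'|^2-2\sech^2t\,|\phi|^2=\int_{t_0}^bY^2|(\phi/Y)'|^2+\frac{Y'(b)}{Y(b)}|\phi(b)|^2 .
\end{equation}
Taking $t_0=0$ and $Y=\tanh t$ settles $n=\pm1$. For $n=0$, positivity on $[-1,1]$ holds because $1-t\tanh t>0$ there. On $[1,b]$ we use \eqref{gs} with $Y=(t-1+\coth1)\tanh t-1$. Since $\coth 1<4/3$, for large $b$ we have $0<Y(b)/Y'(b)=b-2+\coth1+o(1)<b-2/3$. The interval $[-b,-1]$ is symmetric.
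\end{proof}

\section{Asymptotic behavior of the surfaces}\label{s3}

\begin{Prop}\label{propS}
Assume \eqref{H}. After translations in $x$, there are $\tau\to0$, $\tau_*=\tau(1+o(1))$ and a fixed $R_0$ such that:
\begin{enumerate}
\item $\tau^{-1}S\to\mathcal K$ smoothly on compact sets, with multiplicity one.
\item Outside this neck, $S$ consists of the graphs of two functions $u^-<u^+$ on $\T\setminus D_{R_0\tau}$, with
\begin{equation}\label{estu}
|u^\pm|\le C\tau|\log\tau|,\qquad r^m|\nabla^mu^\pm|\le C_m\tau\quad(m\ge1).
\end{equation}
\item $u^\pm=\pm\tau_*\Phi+O(\tau^{3/2})$ in $C^1(\T\setminus D_{r_0})$.
\item Setting $\sigma:=\tau^{2/3}$ and $L:=\log(2\sigma/\tau)$, we have
\begin{equation}\label{match}
\av\Phi_\sigma=L+o(1),\qquad\text{and hence}\quad|\log\tau|=\frac{2\pi}\mu+O(1).
\end{equation}
\end{enumerate}
\end{Prop}

The proof is given after three lemmas.

\begin{Lem}\label{lem1}
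After translations in $x$, there are $\tau\to0$ and $o=(0,z_0)$ such that $\tau^{-1}(S-o)$ converges with multiplicity one to a catenoid of waist radius $1$ centered at $0$. For $R_0$ large, $S\setminus B_{R_0\tau}(o)$ has two components $S^\pm$. Each $S^\pm-o$ converges smoothly to a punctured horizontal torus. If $\tau\ll s\ll1$, each $s^{-1}(S^\pm-o)$ subconverges smoothly to a punctured plane through $0$.
\end{Lem}
\begin{proof}
By \eqref{GB} the metric \eqref{metric} converges to the flat one near $S$. By monotonicity and connectedness $S$ has bounded diameter. If $|A|$ were bounded, $S$ would converge smoothly to a closed minimal surface of the flat $\T\times\R$. This is a horizontal torus, contradicting \eqref{GB}.

Blowing up at a maximum point of $|A|$, we obtain a complete, embedded, nonflat minimal surface in $\R^3$ with $\int|A|^2\le8\pi$. By Osserman's classification \cite{O} it is a catenoid, and equality holds. Thus the multiplicity is one. There is no other component, since it would be a plane and every plane meets the catenoid. This defines $\tau$ and $o$.

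Let $d$ be the distance from $o$. The catenoid takes up all the curvature in \eqref{GB}. By the small total curvature estimate of Choi--Schoen \cite{CS}, $d|A|\to0$ at points where $d/\tau\to\infty$. So $S-o$ converges, smoothly away from $0$, to a horizontal torus. The multiplicity is two by \eqref{GB}, and embeddedness gives two ordered graphs.

By monotonicity the area ratios at scales $\tau\ll s\ll1$ tend to $2$. The blow-ups at these scales are therefore cones. They are embedded and totally geodesic away from $0$, so they are double planes. It follows that $S$ is almost orthogonal to the spheres $\{d=s\}$ for $R_0\tau\le s\le r_0$. This part of $S$ thus consists of two annuli, each joining an end of the catenoid to one of the two graphs.
\end{proof}

\begin{Lem}\label{lem2}
The limit catenoid is $\mathcal K$, part (2) of Proposition \ref{propS} holds, and $\mu^{-1}\le C|\log\tau|$.
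\end{Lem}
\begin{proof}
Let $K=\max_Sd|\nabla z|$. On $S^\pm$, the function $z$ differs from a constant by at most $CK(1+|\log d|)$. Integrating \eqref{eqz} over $S^\pm$, and using $|\nabla z|^2\le|\nabla z|\le K/d$, we get $|\int_{S^\pm}h(z)|\le C(\tau+\ell K)$. Since $h'\le2\mu$, it follows that on $S^\pm$
\begin{equation}\label{hz}
|h(z)|\le C(\tau+\ell K)(1+|\log d|),\qquad|\Delta_Sz|\le C(\tau+\ell K)/d .
\end{equation}

Suppose that $K/\tau\to\infty$. Then $K$ is attained at a point $p$, say on $S^+$, with $s=d(p)\ge K\gg\tau$. By \eqref{hz}, the flux of $z$ through each circle $S^+\cap\{d=\text{const}\le r_0\}$ is $o(K)$. After scaling by $s$, the functions $(z-z(p))/K$ converge in $C^1_{loc}$ to a harmonic function on a punctured plane or a punctured torus. It has zero flux around the puncture, and its gradient is bounded by $1/d$, with equality at one point. The singularity is then removable and the function is constant, a contradiction.

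Thus $|\nabla z|\le C\tau/d$. Hence the axis of the catenoid is vertical and $S^\pm$ are graphs. The derivative bounds in \eqref{estu} follow from \eqref{equ}, \eqref{hz} and interior estimates.

The flux of $z$ through the neck is $2\pi\tau(1+o(1))$, so \eqref{eqz} gives $\int_{S^\pm}h(z)=\pm2\pi\tau(1+o(1))$. Consequently $\max z\ge c\tau/\mu$ and $\min z\le-c\tau/\mu$ for some $c>0$. Since $\max z-\min z\le C\tau|\log\tau|$, the remaining claims follow.
\end{proof}

\begin{Lem}\label{lem3}
Let $w$ be a function on $\T\setminus D_{R_0\tau}$ such that
\begin{equation}\label{hypw}
|w|\le C|\log\tau|,\qquad r|\nabla w|\le C,\qquad|\Delta w+\mu w|\le C\Big(\frac{\tau^2}{r^4}+\frac{\tau|\log\tau|}{r^2}\Big).
\end{equation}
Put $c=\sigma\av{\partial_rw}_\sigma$. Then $w=c\Phi+O(\tau^{1/2})$ in $C^1(\T\setminus D_\delta)$ for each fixed $\delta>0$, and
\begin{align}
r\av{\partial_rw}_r&=c+O\big(\tau^2r^{-2}+\tau\log^2\tau+\mu|\log\tau|r^2\big),&&R_0\tau\le r\le r_0,\label{flux}\\
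\av w_r&=c\big(\av\Phi_\sigma+\log(r/\sigma)\big)+O(\tau^2r^{-2}+\tau^{1/2}),&&R_0\tau\le r\le\sigma.\label{mean}
\end{align}
\end{Lem}
\begin{proof}
Let $E=\Delta w+\mu w$, so that $\int_{\T\setminus D_\sigma}|E|\le C\tau^{2/3}$. By Lemma \ref{lem2}, $|\Phi|\le C|\log\tau|$ outside $D_\sigma$. By Green's formula,
\[
\int_{\partial D_\sigma}\big(\Phi(x-\cdot)\,\partial_rw-w\,\partial_r[\Phi(x-\cdot)]\big)+\int_{\T\setminus D_\sigma}\Phi(x-\cdot)E
\]
equals $2\pi w(x)$ for $x\notin\overline{D_\sigma}$, and it vanishes for $x=0$. For $x\notin D_{\delta/2}$ this gives $w=c\Phi+O(\tau^{2/3}|\log\tau|)$, and the $C^1$ bound follows from interior estimates. For $x=0$ it gives $\av w_\sigma=c\av\Phi_\sigma+O(\tau^{2/3}|\log\tau|)$. Integrating $\partial_r(r\partial_r\av w_r)=r\av{E-\mu w}_r$ from $\sigma$, once and then twice, we obtain \eqref{flux} and \eqref{mean}.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{propS}]
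By \eqref{equ} and \eqref{estu}, Lemma \ref{lem3} applies to $w^\pm=u^\pm/\tau$. Let $c^\pm$ be the corresponding constants. We know that $w^\pm(\tau x)-z_0/\tau\to\pm\operatorname{arccosh}|x|$. Taking $r=R\tau$ in \eqref{flux}, and letting first $j$ and then $R$ tend to infinity, we find $c^\pm\to\pm1$.

Integrating \eqref{eqz} over $S$ gives $\mu\int_{\T\setminus D_\sigma}(w^++w^-)=O(\tau\log^2\tau)$. On the other hand $\mu\int_{\T\setminus D_\sigma}w^\pm=2\pi c^\pm+O(\tau^{2/3})$. So $c^++c^-=O(\tau^{2/3})$, which proves (3) with $\tau_*=c^+\tau$.

Now take $r=R\tau$ in \eqref{mean}. The sum of the two identities gives $z_0=o(\tau)$, which proves (1). Since $\operatorname{arccosh}R=\log2R+O(R^{-2})$, their difference gives $\av\Phi_\sigma+\log(\tau/\sigma)\to\log2$. Finally $\av\Phi_\sigma=\log\sigma+2\pi/\mu+O(1)$, and (4) follows.
\end{proof}

\section{The finite-dimensional reduction}\label{s4}

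For $P\in\R$ and $X=(c,q,a)\in\C\times\C\times\C^2$ define
\begin{equation}\label{defm}
\begin{split}
\mathfrak m_{\theta,P}(X):={}&(|\theta|^2-\mu)|c|^2+4\pi\re\big[\bar c\,(q+i\theta\cdot a)\big]-2\pi P|q|^2\\
&+2\pi\Big(\Psi_\theta(0)|q|^2+2\re\big[\bar q\,a\cdot\nabla\Psi_\theta(0)\big]-\bar a\cdot\nabla^2\Psi_\theta(0)a\Big).
\end{split}
\end{equation}
Here the dot product is complex bilinear.

\begin{Prop}\label{propR}
There are numbers $P_1=\frac{2\pi}\mu-\frac12+o(1)$ and $P_2=\frac{5\pi}{3\mu}+O(1)$ such that, for large $j$ and all $\theta\in\Theta$,
\begin{align*}
\ind_\theta+\nul_\theta&\le n_\theta^0+n_\le\big(\mathfrak m_{\theta,P_1}-\tau^{1/5}|X|^2\big),\\
\ind_\theta&\ge n_\theta+n_-\big(\mathfrak m_{\theta,P_2}+\tau^{1/5}|X|^2\big).
\end{align*}
\end{Prop}

The proof occupies this section. By \eqref{match}, every positive power of $\tau$ is negligible compared with every power of $\mu$.

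\subsection{Estimates on the neck}
By \eqref{metric} and \eqref{estu}, on the two graphs
\begin{equation}\label{coef}
\text{the metric is }\ dx^2+O\Big(\frac{\tau^2}{r^2}+\tau|\log\tau|\Big),\qquad
|A|^2+2\ell^2=\mu+O\Big(\frac{\tau^2}{r^4}+\frac\tau{r^2}\Big).
\end{equation}
Let $N=S\cap\{r\le\sigma\}$, and let $Q_N$ be the part of $Q$ over $N$. For fixed $b$, we identify the core $S\cap\{r\le\tau\cosh b\}$ with $[-b,b]\times\Sp^1$. We do this by maps which converge after scaling to the parametrization of $\mathcal K$ and which preserve the polar angle on the boundary. In this way \eqref{constr} makes sense on $S$. For $f\in H_\theta(S)$, let $F^\pm\in H_\theta(\T)$ be equal to $f$ on the graph of $u^\pm$ for $r\ge\sigma$, and harmonic in $D_\sigma$.

\begin{Lem}\label{lemN}
One can fix $b$ so that, for large $j$, every $f$ satisfying \eqref{constr} obeys
\[
Q_N(f)\ge\sum_\pm\Big[(1-C\tau^{1/3})\int_{D_\sigma}|\nabla F^\pm|^2+\frac{2\pi}{L-1/2}|\av{F^\pm}_\sigma|^2\Big].
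\]
Moreover $Q_N(f)>0$ unless $f=0$ on $N$.
\end{Lem}
\begin{proof}
By smooth convergence, Lemma \ref{lemK} holds for $Q$ on the core. On each of the two remaining annuli we use the variable $t=\log(2r/\tau)\in[b',L]$, where $b'=\log(2\cosh b)=b+O(e^{-2b})$. By \eqref{coef}, such an annulus contributes at least
\[
\int\big((1-Ce^{-2t})|\nabla f|^2-Ce^{-2t}|f|^2\big)\,dt\,d\varphi ,
\]
with $C$ independent of $b$. This expression splits over the Fourier modes.

For $n\ne0$ the last term is absorbed by the angular derivative, and we keep only the interval $[L/2,L]$. There $e^{-2t}\le e^{-L}\le\tau^{1/3}$, and
\[
\int_{L/2}^L|f_n'|^2+n^2|f_n|^2\ge|n|\tanh(|n|L/2)\,|f_n(L)|^2 .
\]
Since $\int_{D_\sigma}|\nabla F^\pm|^2=2\pi\sum|n||f_n(L)|^2$, we obtain the first term of the claim.

For $n=0$, the bound $|f_0(t)|^2\le2|f_0(b')|^2+2t\int_{b'}^t|f_0'|^2$ gives
\[
\int_{b'}^Le^{-2t}|f_0|^2\le Ce^{-2b}|f_0(b')|^2+C\int_{b'}^Le^{-t}|f_0'|^2 .
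\]
We add the boundary term provided by Lemma \ref{lemK}. By the Cauchy--Schwarz inequality, the mode $n=0$ then contributes at least $2\pi$ times
\[
\Big(\frac1{b-2/3}-Ce^{-2b}\Big)|f_0(b')|^2+\int_{b'}^L(1-Ce^{-t})|f_0'|^2\ \ge\ \frac{|f_0(L)|^2}{L-2/3+Ce^{-b}} .
\]
We fix $b$ so large that $Ce^{-b}<1/6$. The same lower bounds show that $Q_N(f)$ vanishes only if $f=0$ on the core and $\nabla f=0$ on the annuli.
\end{proof}

\subsection{Comparison with a form on the flat torus}
Let $\nu$ be the unit normal which points upward on $S^+$ and downward on $S^-$. Let $T_1,T_2$ be the normal components of the Killing fields $\partial_{x_1},\partial_{x_2}$. On $S\cap\{r<3r_0\}$, let $T_3$ be the normal component of the rotation of the $(\re z_1,\re z_2)$-plane, normalized to equal $\partial_z$ at $x=0$. The $z$-component of this rotation is $v=\cos(\sqrt2\ell x_1)\cos(\sqrt2\ell x_2)$, and $(\Delta+\mu)v=0$.

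For $(a,\beta)\in\C^2\times\C$ consider the exact Jacobi field
\[
J:=-\tau_*^{-1}(a_1T_1+a_2T_2)+\beta T_3 .
\]
By Proposition \ref{propS}(3),
\begin{equation}\label{J}
J=a\cdot\nabla\Phi\pm\beta v+O\big(\tau^{1/2}(|a|+|\beta|)\big)\qquad\text{on }S^\pm\cap\{r_0\le r\le2r_0\}.
\end{equation}
Fix a real $\eta\in C_c^\infty(D_{2r_0})$ with $\eta=1$ on $D_{r_0}$, and regard $\eta J$ as an element of $H_\theta(S)$. Integration by parts gives
\begin{equation}\label{QJ}
Q(f+\eta J)=Q(f)+2\re\int_SJ\,(2\nabla\eta\cdot\nabla\bar f+\bar f\Delta\eta)+\int_S|\nabla\eta|^2|J|^2 .
\end{equation}
The last two integrals only involve the region in \eqref{J}. This is why no estimate for $J$ near the waist is needed.

On the flat torus we set $\mathcal D(F)=\int_\T|\nabla F|^2-\mu|F|^2$ and
\begin{align*}
\mathcal D(F;\psi)&:=\mathcal D(F)+2\re\int_\T\psi\,(2\nabla\eta\cdot\nabla\bar F+\bar F\Delta\eta)+\int_\T|\nabla\eta|^2|\psi|^2,\\
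\mathcal E_{\rho,\varepsilon}(F^+,F^-,a,\beta)&:=\sum_\pm\Big[\mathcal D(F^\pm;a\cdot\nabla\Phi\pm\beta v)+\frac{2\pi}\rho|\av{F^\pm}_\sigma|^2+\varepsilon\big(\|F^\pm\|^2+|a|^2+|\beta|^2\big)\Big].
\end{align*}
We shall use the elementary inequalities
\begin{equation}\label{hardy}
|\av F_\sigma|^2\le C|\log\tau|\,\|F\|^2,\qquad
\int_{\T\setminus D_\sigma}\frac{|F|^2}{r^2}\le C\log^2\tau\,\|F\|^2,\qquad
\int_{D_\sigma}|F|^2\le C\sigma\|F\|^2 .
\end{equation}

\begin{Lem}\label{lemE}
Let $\rho_1=L-\frac12$, $\rho_2=L/2$ and $\varepsilon=\tau^{1/4}$. Then
\[
\ind_\theta+\nul_\theta\le1+n_\le(\mathcal E_{\rho_1,-\varepsilon}),\qquad
\ind_\theta\ge1+n_-(\mathcal E_{\rho_2,\varepsilon}).
\]
\end{Lem}
\begin{proof}
By \eqref{coef} and \eqref{hardy}, the part of $Q$ over $S^\pm\cap\{r\ge\sigma\}$ equals
\begin{equation}\label{ext}
\int_{\T\setminus D_\sigma}\big(|\nabla F^\pm|^2-\mu|F^\pm|^2\big)+O(\tau^{1/2}\|F^\pm\|^2).
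\end{equation}

\emph{Upper bound.} On the core, $T_1,T_2,T_3$ converge, up to sign and order, to the last three functions in \eqref{jac}. No nontrivial combination of these satisfies \eqref{constr}. So the functions $f+\eta J$, with $f$ satisfying \eqref{constr}, form a subspace of codimension one, and $(f,a,\beta)$ are coordinates on it. By Lemma \ref{lemN}, \eqref{J}, \eqref{QJ} and \eqref{ext},
\[
Q(f+\eta J)\ge\mathcal E_{\rho_1,-\varepsilon}(F^+,F^-,a,\beta).
\]
By the last assertion of Lemma \ref{lemN}, $Q$ is positive definite on the kernel of the map $f+\eta J\mapsto(F^+,F^-,a,\beta)$. The first inequality follows.

\emph{Lower bound.} Given arbitrary $F^\pm\in H_\theta(\T)$, let $f=F^\pm$ on $S^\pm\cap\{r\ge\sigma\}$. Extend $f$ to the two cylinders $L/2\le t\le L$ as a flat harmonic function vanishing at $t=L/2$, and by zero to the rest of $N$. The Dirichlet integral over each cylinder is at most
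\[
(1+C\tau^{1/3})\Big(\int_{D_\sigma}|\nabla F^\pm|^2+\frac{2\pi}{L/2}|\av{F^\pm}_\sigma|^2\Big).
\]
With \eqref{J}--\eqref{ext} this gives $Q(f+\eta J)\le\mathcal E_{\rho_2,\varepsilon}(F^+,F^-,a,\beta)$. Since $\mathcal K$ is unstable, there is a function supported in the core on which $Q$ is negative. It is $Q$-orthogonal to $f$, whose support it avoids, and to $\eta J$, which is a Jacobi field on the core. This gives one more negative direction.
\end{proof}

\subsection{The proof of Proposition \ref{propR}}
\begin{proof}
Write $F^\pm=F\pm\widetilde F$. Then $\frac12\mathcal E_{\rho,\pm\varepsilon}$ is the sum of a form in $(\widetilde F,\beta)$ and a form in $(F,a)$.

\emph{Step 1. The form in $(\widetilde F,\beta)$.} Without the $\varepsilon$-term it equals $\mathcal D(V)+\frac{2\pi}\rho|m|^2$, where $V=\widetilde F+\beta\eta v$ and $m=\av{\widetilde F}_\sigma$. Since $\av v_\sigma\to1$, we may use $(V,m)$ as coordinates. By \eqref{hardy} the $\varepsilon$-term is $O(\varepsilon|\log\tau|)(\|V\|^2+|m|^2)$. The eigenvalues $|\xi|^2-\mu$ of $\mathcal D$ lie in $\frac\mu2\Z$, so this term does not change the sign of any nonzero one, nor that of $2\pi/\rho$. Hence this form has $n_-\ge n_\theta$ and $n_\le\le n_\theta^0$.

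\emph{Step 2. The form in $(F,a)$.} We introduce a variable $q\in\C$ and subtract $2\pi\rho|q-\av F_\sigma/\rho|^2$. This increases $n_-$ and $n_\le$ by one, which accounts for the term $1$ in Lemma \ref{lemE}. With $\psi=a\cdot\nabla\Phi$, and without the $\varepsilon$-term, the new form is
\[
\mathcal F=\mathcal D(F;\psi)+4\pi\re\big(\bar q\av F_\sigma\big)-2\pi\rho|q|^2 .
\]
Write $F=c_0e^{i\theta\cdot x}+F^\perp$ with $F^\perp$ orthogonal to $e^{i\theta\cdot x}$. The form $\mathcal D$ is uniformly coercive in $F^\perp$. Minimizing over $F^\perp$ therefore leaves a form in $(c_0,q,a)$ with the same $n_-$ and $n_\le$. By \eqref{hardy}, the $\varepsilon$-term changes its coefficients by $O(\varepsilon|\log\tau|)$. We replace $c_0$ by
\[
c:=c_0+\int_\T\eta\psi\,e^{-i\theta\cdot x}.
\]
This change of variables is bounded and has a bounded inverse.

\emph{Step 3. The minimum of $\mathcal F$.} Let $\chi=2\nabla\eta\cdot\nabla\psi+\psi\Delta\eta$, and let $\delta_\sigma$ be the uniform probability measure on $\partial D_\sigma$. The cross term in $\mathcal D(F;\psi)$ is $-2\re\int\chi\bar F$. For some multiplier $\lambda\in\C$, the minimizer $F$ satisfies the first of the equations
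\begin{equation}\label{EL}
(\Delta+\mu)F=2\pi q\delta_\sigma-\chi-\lambda e^{i\theta\cdot x},\qquad
(\Delta+\mu)(\eta\psi)=\chi+2\pi a\cdot\nabla\delta_0 .
\end{equation}
Adding them and comparing Fourier coefficients, we obtain
\begin{equation}\label{sol}
\begin{split}
F+\eta\psi&=ce^{i\theta\cdot x}+q\,G_\theta*\delta_\sigma+a\cdot\nabla G_\theta,\\
\lambda&=(|\theta|^2-\mu)c+2\pi(q+i\theta\cdot a)+O(\sigma|q|).
\end{split}
\end{equation}
Testing the first equation in \eqref{EL} with $\bar F$ gives
\[
\mathcal D(F)=\re\Big[\int\bar\chi F-2\pi\bar q\av F_\sigma+\lambda\bar c_0\Big].
\]
Next we test the conjugate of the second equation with $F$, which is smooth near $0$. We have $\av\psi_\sigma=0$ because $\Phi$ is even, and $-\re\int\eta\bar\psi\chi=\int|\nabla\eta|^2|\psi|^2$. Hence
\[
\re\int\bar\chi F=\int|\nabla\eta|^2|\psi|^2+\re\big[2\pi\bar a\cdot\nabla F(0)-\lambda(\bar c-\bar c_0)\big].
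\]
Combining the last two identities,
\begin{equation}\label{minF}
\min\mathcal F=\re\big[2\pi\bar q\av F_\sigma-2\pi\bar a\cdot\nabla F(0)+\lambda\bar c\big]-2\pi\rho|q|^2 .
\end{equation}
By \eqref{sol}, $F=ce^{i\theta\cdot x}+q(G_0+\Psi_\theta)*\delta_\sigma+a\cdot\nabla\Psi_\theta$ in $D_{r_0}$. The function $G_0*\delta_\sigma$ is even, and its mean on $\partial D_\sigma$ is $\av{G_0}_\sigma+O(\sigma)$. Up to errors $O(\sigma|X|)$ we thus have
\begin{align*}
\av F_\sigma&=c+q\big(\av\Phi_\sigma-\tfrac{2\pi}\mu+\Psi_\theta(0)\big)+a\cdot\nabla\Psi_\theta(0),\\
\nabla F(0)&=ic\,\theta+q\nabla\Psi_\theta(0)+\nabla^2\Psi_\theta(0)a .
\end{align*}
Insert this in \eqref{minF} and recall that $\nabla\Psi_\theta(0)$ is imaginary. We find
\[
\min\mathcal F=\mathfrak m_{\theta,P}(X)+O(\sigma|X|^2),\qquad P=\frac{2\pi}\mu+\rho-\av\Phi_\sigma .
\]
By \eqref{match}, $\av\Phi_\sigma=L+o(1)$ and $L=\frac{2\pi}{3\mu}+O(1)$. So $\rho_1$ and $\rho_2$ give the stated values of $P_1$ and $P_2$. Since $\sigma+\varepsilon|\log\tau|=o(\tau^{1/5})$, the proposition follows from Lemma \ref{lemE}.
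\end{proof}

\section{The Morse index of the doublings}\label{s5}

In this section $\mathbf H$ and $B$ refer to the lattice $\Lambda_\infty$.

\begin{Prop}\label{propI}
For large $j$ the following statements hold.
\begin{enumerate}
\item $\ind_0\ge n_0+1$ and $\ind_0+\nul_0\le n_0^0+3$.
\item $\ind_\theta+\nul_\theta\le n_\theta^0+3$ for all $\theta\in\Theta\setminus\{0\}$.
\item If $\theta\to\theta_\infty\ne0$ and $\det\mathbf H(\theta_\infty)\ne0$, then $\nul_\theta=0$. Moreover $\ind_\theta=3$ if this determinant is positive, and $\ind_\theta=2$ if it is negative.
\item If $\Lambda_\infty$ is hexagonal, then $\ind_\theta\ge n_\theta+3$ for all $\theta\in\Theta\setminus\{0\}$.
\end{enumerate}
\end{Prop}
\begin{proof}
We apply Proposition \ref{propR} along an arbitrary sequence of characters. Let $P$ be $P_1$ or $P_2$, and put $p=\lim\mu P>0$.

\emph{Case 1: $\theta=0$.} Here $\mathfrak m_{0,P}=-\mu|c|^2+4\pi\re(\bar cq)-2\pi P|q|^2$. Its value at $(0,1,0)$ is $-2\pi P$. On the other hand
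\[
\mathfrak m_{0,P_1}\Big(1,\frac\mu{2\pi},0\Big)=\frac{\mu^2}{4\pi}(1+o(1))\gg\tau^{1/5}.
\]
This proves (1).

\emph{Case 2: $\theta\to\theta_\infty\ne0$.} Then $n_\theta=n_\theta^0=0$. Substitute $q=\sqrt\mu\,\tilde q$. The two forms in Proposition \ref{propR} converge to
\[
|\theta_\infty|^2\Big|c+\frac{2\pi i\,\theta_\infty\cdot a}{|\theta_\infty|^2}\Big|^2-2\pi p|\tilde q|^2-2\pi\,\bar a\cdot\mathbf H(\theta_\infty)a .
\]
There is a positive direction, which gives (2). Since $\operatorname{tr}\mathbf H=2\pi$, we also get (3). For the hexagonal lattice, Lemmas \ref{lemH} and \ref{lemhex} give
\begin{equation}\label{Hpos}
\mathbf H(\theta)\ge\frac{|\theta|^2}{80}\,\mathrm{Id}\qquad\text{for $\theta\ne0$ in the Voronoi cell of }\Lambda_\infty^*,
\end{equation}
and (4) follows.

\emph{Case 3: $0\ne\theta\to0$.} By \eqref{59} we may assume that $\sqrt\mu/|\theta|\to t\in[0,\sqrt2]$, and also that $e:=\theta/|\theta|\to e_\infty$. By \eqref{small} and the smooth dependence of $\Psi_\theta$ on its parameters,
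\[
\frac{e^\perp\cdot\nabla^2\Psi_\theta(0)e^\perp}{|\theta|^2}\longrightarrow\gamma:=\lim_{s\to0}\frac{e_\infty^\perp\cdot\mathbf H(se_\infty)e_\infty^\perp}{s^2}.
\]
Substitute $c=\tilde c/|\theta|$, $q=\sqrt\mu\,\tilde q$ and $a=\tilde a_1e+\tilde a_2e^\perp/|\theta|$. We use \eqref{small} and $\tau^{1/5}/\mu\to0$. The two forms converge to
\[
(1-t^2)|\tilde c|^2+4\pi\re\big[\bar{\tilde c}\,(t\tilde q+i\tilde a_1)\big]-2\pi p|\tilde q|^2-2\pi\gamma|\tilde a_2|^2 .
\]
In the variables $\tilde c$ and $t\tilde q+i\tilde a_1$, the first two terms have one positive and one negative direction. This gives (2). In the hexagonal case $\gamma\ge1/80$ by \eqref{Hpos}. There are then three negative directions, which gives (4).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th1}]
By \eqref{bloch}, \eqref{59} and Proposition \ref{propI}(1)--(2),
\begin{equation}\label{upper}
\ind(M)+\nul(M)\le3k+9=3g+6 .
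\end{equation}
The points $w=i\theta/2\pi$, $\theta\in\Theta$, represent the grid $k^{-1/2}\Z^2$ modulo $\Lambda$. So they become equidistributed in the Voronoi cell of $\Lambda_\infty$. By Lemma \ref{lemH}, $\det\mathbf H=\pi^2-\frac14|B(w)|^2$.

Proposition \ref{propI}(3) holds along every sequence of characters. Hence it holds uniformly on compact subsets of $\{w\ne0,\ |B(w)|\ne2\pi\}$, a set of full measure by Lemma \ref{lemB}. The contribution of each remaining character is bounded. Dividing \eqref{bloch} by $k$, we obtain the two limits. The inequalities $0<\kappa(\Z[i])<1$ are part of Lemma \ref{lemB}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th2}]
By Proposition \ref{propI}(1), (4) and \eqref{59},
\[
\ind(M)\ge3(k-1)+1+5=3g.
\]
No nonzero Killing field is tangent to a closed surface of genus at least two, so $\nul(M)\ge6$. By \eqref{upper} both inequalities are equalities.

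Next we show that every lattice $\Lambda_\infty$ of covolume one occurs in \eqref{H}. We use the following theorem of Ketover \cite{Ke}: a round lens space $L(k,q)$ with $q\not\equiv\pm1\pmod k$ contains an embedded minimal surface of genus two and area less than $4\pi^2/k$.

Write $\Lambda_\infty^*=2\pi\mathsf A\Z^2$ with $\det\mathsf A=1$. Choose integer matrices $\mathsf A_j$ with $\mathsf A_j/j\to\mathsf A$, each of whose rows has coprime entries. This is possible by the prime number theorem, taking distinct primes with signs as entries. Let $\Gamma_j\subset\mathbf T$ be the common kernel of the characters in $\mathsf A_j\Z^2\subset\Z^2$. Then $k_j=\det\mathsf A_j$ and $\Lambda_{\Gamma_j}\to\Lambda_\infty$. By coprimality $\Gamma_j$ meets both factors of $\mathbf T$ trivially, so $\Sp^3/\Gamma_j$ is a lens space $L(k_j,q_j)$. Since $\Gamma_j$ becomes dense, $q_j\not\equiv\pm1$. The lift of Ketover's surface is connected by Frankel's theorem, has genus $k_j+1$, and belongs to $\mathcal M(\Gamma_j)$.

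Finally, $\kappa$ is continuous on the connected space of lattices. It equals $1$ at the hexagonal lattice and has infimum $0$ (Lemmas \ref{lemB} and \ref{lemhex}). By Theorem \ref{th1}, every number in $(2,3]$ is a limit of ratios. A diagonal sequence gives the value $2$.
\end{proof}

\section{The proof of Theorem \ref{th3}}\label{s6}

\begin{proof}
Suppose that, along a subsequence, the quotients $S$ and $\widehat S$ do not differ by a translation in $x$. Normalize both as in Proposition \ref{propS}. By \eqref{match},
\[
\log\frac2\tau=\lim_{r\to0}(\Phi-\log r)+o(1).
\]
The limit on the right depends only on $\Gamma$, so $\hat\tau/\tau\to1$.

\emph{Step 1. The difference of the two surfaces.} The slices of the two necks by $\{z=0\}$ are polar graphs, which converge after scaling to the unit circle. Translate $\widehat S$ by $o(\tau)$ so that the two curves have the same maximum of $x_1$ and the same maximum of $x_2$. Comparing the polar radii at the maximum points, we see that the curves meet at points which converge after scaling to $(1,0,0)$ and to $(0,1,0)$.

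Choose a vector field $W$ transverse to $\mathcal K$ and equal to $\pm\partial_z$ on the two ends $r\ge R_0$, and transplant it to $S$. In our coordinates $\widehat S=\{p+f(p)W(p):p\in S\}$ for some $f\not\equiv0$. On the graphs, $f$ equals $f^\pm=\pm(\hat u^\pm-u^\pm)$. Let $w$ be the multiple of $f$ for which
\begin{equation}\label{norm}
\sup_{r\le2R_0\tau}|w|+\max_\pm\sup_{r\ge R_0\tau}r|\nabla w^\pm|=1 .
\end{equation}
Then $|w^\pm|\le C(1+\log(r/\tau))$.

Subtracting the two minimal surface equations, we obtain a homogeneous linear elliptic equation for $w$. On the graphs, \eqref{equ} and \eqref{estu} give
\[
|\Delta w^\pm+\mu w^\pm|\le C\Big(\frac{\tau^2}{r^2}+\tau|\log\tau|\Big)\Big(|\nabla^2w^\pm|+\frac{|\nabla w^\pm|}r\Big)+\frac{C\tau}{r^2}|w^\pm| .
\]
Since $\mu|\log\tau|\le C$, Schauder estimates yield $r^2|\nabla^2w^\pm|\le C$. So $w^\pm$ satisfy \eqref{hypw}. Let $c^\pm\to c^\pm_\infty$ be the constants of Lemma \ref{lem3}.

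\emph{Step 2. The limit on the neck.} After scaling by $\tau$, the functions $w\,(W\cdot\nu)$ converge in $C^2_{loc}$ to a Jacobi field on $\mathcal K$ which is $O(1+|t|)$. By \eqref{jac} it has the form
\[
\alpha_0(t\tanh t-1)+\alpha_3\tanh t+(\alpha_1\cos\varphi+\alpha_2\sin\varphi)\sech t .
\]
By \eqref{mean} and \eqref{match}, $\lim_j\av{w^\pm}_{R\tau}=c_\infty^\pm\log2R+O(R^{-2})$. Therefore
\[
\alpha_0(\log2R-1)\pm\alpha_3=c_\infty^\pm\log2R+o(1)\qquad\text{as }R\to\infty .
\]
This forces $\alpha_0=\alpha_3=c_\infty^\pm=0$. The two intersection points of Step 1 then give $\alpha_1=\alpha_2=0$.

\emph{Step 3. Conclusion.} By Step 2, the first term in \eqref{norm} tends to $0$, and the second is attained at a radius $s$ with $s/\tau\to\infty$. Since $c^\pm\to0$, Lemma \ref{lem3} shows that $\nabla w^\pm\to0$ outside every fixed disc. Thus $s\to0$.

Now scale by $s$ and subtract a constant. By \eqref{hypw}, one of $w^\pm$ converges in $C^1_{loc}$ to a harmonic function on $\R^2\setminus\{0\}$. Its gradient is bounded by $1/r$, with equality at one point, and its flux is zero by \eqref{flux}. As in Lemma \ref{lem2}, it must be constant. This contradiction completes the proof.
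\end{proof}

\appendix
\section{The function $B$}

For $n\ge2$ let $s_{2n}=\sum_{\lambda\in\Lambda\setminus\{0\}}\lambda^{-2n}$, and put $\phi(w)=\sum_{n\ge2}s_{2n}w^{2n-1}$. When $|w|$ is less than the minimal length in $\Lambda$, we have $\zeta=w^{-1}-\phi$ and $\wp=w^{-2}+\phi'$. Hence
\begin{equation}\label{Bexp}
B(w)=-2\pi\frac{\bar w}w+(s_2w+\pi\bar w+\phi)^2-\frac{2\phi}w-\phi' .
\end{equation}

\begin{Lem}\label{lemB}
For every $\Lambda$ the set $\{|B|=2\pi\}$ has measure zero. The function $\kappa$ is continuous and positive, $\inf\kappa=0$, and $\kappa(\Z[i])<1$.
\end{Lem}
\begin{proof}
For $w=|w|e^{i\alpha}\to0$, \eqref{Bexp} gives
\[
|B(w)|=2\pi-|w|^2\re\big[(\pi+s_2e^{2i\alpha})^2-5s_4e^{4i\alpha}\big]+O(|w|^4).
\]
The bracket has mean $\pi^2$ in $\alpha$. So $\kappa>0$, and the real analytic function $|B|^2-4\pi^2$ on $\C\setminus\Lambda$ is not identically zero. Its zero set is therefore null, and $\kappa$ is continuous by dominated convergence.

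For $\Z[i]$ we have $s_2=0$ by symmetry, and $s_4=\frac{\pi^4}{45}E_4(i)>\frac{\pi^4}{45}$, where $E_4$ is the normalized Eisenstein series. Thus $5s_4>\pi^2$ and the bracket is negative at $\alpha=0$. It follows that $\kappa(\Z[i])<1$.

Finally let $\Lambda=\epsilon\Z+i\epsilon^{-1}\Z$ and $w=t\epsilon+is/\epsilon$, with $0<s<1$. As $\epsilon\to0$, the classical $q$-expansions give $\epsilon Z(w)\to2\pi i(s-\frac12)$, $\epsilon^2\wp(w)\to-\pi^2/3$ and $\epsilon^2s_2\to\pi^2/3$. So $\epsilon^2B(w)\to4\pi^2s(1-s)>0$, and $\kappa\to0$.
\end{proof}

\begin{Lem}\label{lemhex}
If $\Lambda$ is hexagonal, then $|B(w)|\le2\pi-\frac{\pi^2}{10}|w|^2$ for all $w\ne0$ in its Voronoi cell.
\end{Lem}
\begin{proof}
The minimal length $l$ satisfies $l^2=2/\sqrt3$, and $|w|^2\le l^2/3$ in the cell. Put $x=\pi|w|^2$ and $\omega=(w/l)^6$. Then
\[
x\le1.21,\qquad|\omega|\le\frac1{27},\qquad|\omega|\le\frac{x^3}{47.7}.
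\]
By symmetry $s_{m}=0$ unless $6$ divides $m$. So $y:=w\phi(w)=\sum_{n\ge1}g_n\omega^n$ with $g_n=l^{6n}s_{6n}$. The $m$-th hexagonal shell of $\Lambda$ consists of $6m$ points of modulus at least $\frac{\sqrt3}2ml$. Hence
\[
|g_n|\le6+6\cdot\frac{64}{27}\sum_{m\ge2}m^{-5}<6.6 .
\]
By \eqref{Bexp},
\[
w^2B(w)=-x(2-x)+g_1(2x-7)\omega+\Big[y^2+\sum_{n\ge2}g_n(2x-6n-1)\omega^n\Big].
\]
Since $x(7-2x)\le5.55$, the second term has modulus at most $0.768\,x^2$. The modulus of the bracket is at most
\[
\Big(\big(6.6\cdot\tfrac{27}{26}\big)^2+6.6\sum_{n\ge2}(6n+1)27^{2-n}\Big)|\omega|^2\le138\,|\omega|^2\le0.131\,x^2 .
\]
Therefore $|w|^2|B(w)|\le x(2-x)+0.9x^2=2x-x^2/10$, which is the claim.
\end{proof}

\end{document}
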